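\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Qbar{\overline{\mathbb Q}}
\def\p{\mathfrak p}
\def\HH{\mathcal H}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Periods of unitary groups of division algebras]{Periods of unitary groups of division algebras and Shimura's conjecture over CM-fields}
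\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the unitary group of a central simple algebra of degree $n$ over a CM-field. The Tate conjecture predicts that the Petersson norm of an arithmetically normalized coherent cohomology class of $G$ is determined, up to an algebraic factor, by its Hecke eigenvalues and its archimedean type, whatever the algebra may be. For quaternion algebras this was conjectured by Shimura. We prove it for every $n$, for all discrete series in signature $(n-1,1)$ and for a class of discrete series in arbitrary signature. In particular, the automorphic $Q$-periods of the Shimura varieties of Clozel, Kottwitz and Harris--Taylor, to which the Ichino--Ikeda formula does not apply, agree with those attached to hermitian spaces. We express these periods through quotients of two critical $L$-values and compare the resulting Deligne periods. The weight is assumed to be sufficiently regular, and $G$ to be definite at one real place at least.
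\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Deligne's conjecture \cite{deligne} recovers the critical values of the $L$-function of a motive from its periods. It therefore forces relations between the periods of different motives which have the same $L$-function. When the motives are cut out of Shimura varieties, these relations become assertions about Petersson norms of automorphic forms on different groups. Shimura \cite{shimura83} made such assertions for quaternion algebras over a totally real field. One of them says that the norm of an arithmetic eigenform does not depend, up to an algebraic factor, on the finite places at which the algebra ramifies; see \cite{HK,H93,yoshida} for proofs. The present paper treats the corresponding problem for algebras of arbitrary degree.

Let $F$ be a CM-field, let $B$ be a central simple $F$-algebra of degree $n\geq 2$ with an involution of the second kind, and let $G$ be its unitary group. Let $\pi$ be an automorphic representation of $G$ with $\pi_\infty$ in the discrete series. It contributes to the coherent cohomology of a Shimura variety, and we write $Q(\pi)$ for the Petersson norm of a class defined over $\Qbar$. If $B=M_n(F)$, so that $G$ is the group of a hermitian space, these periods have been studied by Harris \cite{H97,H07}, Lin \cite{lin} and Grobner--Harris--Lin \cite{GHL}. The last paper relates them to critical values in signature $(n-1,1)$ and in regular weight, up to an archimedean integral which has since been computed by Januszewski \cite{jan}. Its method is to restrict from $U(n)$ to $U(n-1)$ and to apply the Ichino--Ikeda formula.

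The motives attached to conjugate self-dual representations of $\GL_n$ were, however, first found on other varieties, namely those for which $B$ is a division algebra \cite{clozel91,kottwitz,HT}. In that case $G$ has no subgroup $U(n-1)$. Our main result shows that the periods are nevertheless the same. Here and below, $x\sim y$ means that $x/y\in\Qbar^\times$.

\begin{thm}\label{intro1}
Let $G$ and $G'$ be the unitary groups of two algebras of degree $n$ over $F$. Suppose that both have signature $(n-1,1)$ at the real places in some proper subset, and signature $(n,0)$ at the remaining ones. Let $\pi$ and $\pi'$ be automorphic representations of $G$ and $G'$ with the same Satake parameters at almost all places. Suppose that $\pi_\infty\cong\pi'_\infty$ is a discrete series which is $4n$-regular at the non-compact places. Then
$$Q(\pi)\sim Q(\pi').$$
\end{thm}

There is no restriction on the degree of cohomology, on the Brauer classes of the two algebras, or on the ramification of $\pi$ and $\pi'$. No non-vanishing hypothesis and no hypothesis on archimedean integrals is needed, and the endoscopic classification is not used. Theorem \ref{intro1} is a consequence of a formula for $Q(\pi)$. We denote by $\Pi$ the collection of base changes of the unramified components of $\pi$.

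\begin{thm}\label{intro2}
For each archimedean type $\pi_\infty$ as above there are conjugate self-dual Hecke characters $\chi_1,\chi_2$ of $F$ and a constant $C\in\C^\times$ such that
$$Q(\pi)\sim C\cdot\frac{L^S(2n+\tfrac12,\Pi\otimes\chi_2)}{L^S(n+\tfrac12,\Pi\otimes\chi_1)}$$
for every algebra $B$ and every automorphic representation $\pi$ of type $\pi_\infty$ of its unitary group.
\end{thm}

Both statements are contained in Theorem \ref{main}. That theorem allows arbitrary signatures and all discrete series of ``interval type'', among them the holomorphic ones. In \S\ref{sect:deligne} we apply it to the motives of ball quotients. We find that the motivic $Q$-periods, and the absolute value of the determinant period $\delta$, do not depend on the algebra. Hence neither does the absolute value of the local Deligne period of the tensor product with any other motive.

These results stop short of Deligne's conjecture for the motives attached to division algebras. Petersson norms do not see the argument of the complex number $\delta$, and we do not determine it. We do not evaluate $C$, which cancels in Theorem \ref{intro1}. Finally, our relations hold up to algebraic numbers, and we make no claim about their behaviour under ${\rm Aut}(\C)$.

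\subsection*{About the proofs}
We lift a coherent class by the theta correspondence to a holomorphic form on a group of degree $3n$, and from there to a definite group of degree $7n$. Each lift changes the norm by an $L$-value. For hermitian spaces over an imaginary quadratic field, the idea of lifting higher coherent classes to holomorphic forms is due to Harris \cite{H99,H07}. It rests on the theta classes of Anderson \cite{anderson} and on the local results of Li \cite{li90}. Its difficult part is to show that the lift preserves rationality. For this one decomposes the target space into lines, so that the theta kernel becomes a cup product of theta classes of rank one.

If $B$ is a division algebra, such a decomposition does not exist, and neither do the classes of rank one; compare the vanishing theorem of \cite{clozel93}. We use instead a totally real extension $L^+/F^+$ over which $G$ becomes the group of a hermitian space $H$. At the special points attached to $L=FL^+$, the theta kernel is the pull-back of a single theta class of rank one on the Shimura variety of $U(H)$. A multiplicity one argument shows that this class is rational up to a scalar. We never compute that scalar. We choose $L$ so that $G$ and $G'$ become the group of \emph{the same} space $H$, and then every unknown constant is the same for $G$ and for $G'$.

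\numberwithin{equation}{section}
\section{Preliminaries}

\subsection{Number fields and characters}
We regard $\Qbar$ as a subfield of $\C$. Let $F^+$ be the maximal totally real subfield of $F$, let $\A$ be its ring of adeles, and let $\eta$ be the quadratic character of $F/F^+$. For every real place $v$ of $F^+$ we fix an embedding $\imath_v:F\to\C$ above $v$. We write $[G]=G(F^+)\backslash G(\A)$. If $\xi$ is a character of $[U(1)]$, then $\tilde\xi(z)=\xi(z/\bar z)$ is its base change to $F$. Every character of $U(1)(F^+\otimes\R)$ is the archimedean component of such a $\xi$.

\subsection{Algebras with involution and their unitary groups}\label{sect:groups}
Let $(B,*)$ be a central simple $F$-algebra of degree $n$, with an involution which induces complex conjugation on $F$. Its unitary group over $F^+$ is $G=\{g:gg^*=1\}$. For every real place $v$ we choose an isomorphism $B\otimes_{F,\imath_v}\Qbar\cong M_n(\Qbar)$ which carries $*$ to the adjoint for the form $J_{r_v,s_v}=\diag(1_{r_v},-1_{s_v})$. We call this choice a \emph{frame}. It identifies $G_\infty$ with $\prod_vU(r_v,s_v)$. All framed groups in this paper satisfy the following condition.

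\begin{hyp}\label{hyp}
We have $r_v\geq1$ for all $v$, and $s_v=0$ for at least one $v$.
\end{hyp}

Thus $[G]$ is compact. We fix once and for all a Haar measure on each $U(r,s)$, and we give compact open subgroups of $G(\A_f)$ rational volume. By the Gauss--Bonnet formula, the class of $\vol([G])$ modulo $\Q^\times$ depends only on the signatures. We put $\<f_1,f_2\>=\int_{[G]}f_1\overline{f_2}$.

Let $f$ be an automorphic form on $G$ which is an eigenvector of the spherical Hecke algebras outside a finite set $S$. Unramified base change attaches to $f$ a family $\Pi$ of representations of $\GL_n$ over the completions of $F$ outside $S$. We call $\Pi$ the \emph{parameter} of $f$. For a unitary Hecke character $\chi$, the Euler product $L^S(s,\Pi\otimes\chi)$ converges absolutely and is non-zero for ${\rm Re}(s)>\frac{n+1}2$, because $f$ generates a unitary representation.

\subsection{Discrete series of interval type}\label{sect:ds}
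Consider $U(r,s)$, with $n=r+s$ and $K=U(r)\times U(s)$. Let $e_a$ ($1\le a\le r$) and $f_b$ ($1\le b\le s$) be the standard weights. Let $\p^+$ and $\p^-$ be the upper right and the lower left block of $\mathfrak{gl}_n(\C)$. Let $\zeta_{ab}$, of weight $e_a-f_b$, be the basis of $(\p^-)^*$ dual to the matrix units; we declare it orthonormal. For a module $M$ we write
$$C^\bullet(M)=\textstyle\bigwedge^\bullet(\p^-)^*\otimes M.$$
This is the complex of $K$-modules which computes $H^\bullet(\p^-,M)$.

\begin{defn}
Let $\sigma$ be a discrete series with infinitesimal character $\lambda_1>\dots>\lambda_n$. It is \emph{of interval type} if the $U(s)$-part of its Harish-Chandra parameter is $(\lambda_{m+1},\dots,\lambda_{m+s})$ for some $m$ with $0\le m\le r$. We put $q=r-m$; if $s=0$ we take $m=n$ and $q=0$. We say that $\sigma$ is \emph{$d$-regular} if $\lambda_i-\lambda_{i+1}>d$ for all $i$.
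\end{defn}

For $s\le1$ every discrete series is of interval type. So are the holomorphic ones, for which $q=0$. Both notions are preserved by taking duals. The minimal $K$-type of $\sigma$ has highest weight $\Lambda$, whose coordinates are
\begin{equation}\label{blattner}
\begin{array}{ll}
\lambda_a+a+\frac{s-r-1}2&\text{at }e_a,\quad 1\le a\le m,\\[2pt]
\lambda_{m+s+j}+m+j-\frac{n+1}2&\text{at }e_{m+j},\quad 1\le j\le q,\\[2pt]
\lambda_{m+b}+b-m+\frac{r-s-1}2&\text{at }f_b,\quad 1\le b\le s.
\end{array}
\end{equation}
Put $\zeta_0=\bigwedge_{a>m,\,b}\zeta_{ab}$, and let $W$ be the irreducible $K$-module whose highest weight is $\Lambda$ plus the weight of $\zeta_0$.

\begin{lem}\label{lem:cochains}
The $K$-type $W$ occurs exactly once in $C^\bullet(\sigma)$, in degree $qs$. The $\zeta_0$-coefficient of its highest weight vector $\Xi_\sigma$ is a highest weight vector of the minimal $K$-type of $\sigma$. If $\sigma$ is $1$-regular, then $W$ does not occur in $C^\bullet(\sigma_1)$ for any other irreducible unitary $\sigma_1$ with the infinitesimal character of $\sigma$.
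\end{lem}

\begin{proof}
Let $\lambda$ be the Harish-Chandra parameter of $\sigma$. Let $\rho$ and $\rho_c$ be the half-sums of all roots, resp.\ of the compact roots, which are positive on $\lambda$. Then $\Lambda+2\rho_c=\lambda+\rho$. The positive roots in $\p^-$ are the $f_b-e_a$ with $a>m$. Hence every highest weight $\nu$ in $W\otimes\bigwedge^\bullet\p^-$ has the form $\Lambda-\beta$, where $\beta$ is a sum of distinct positive roots. The case $\beta=0$ occurs once, for the Cartan component in degree $qs$. Since $|\rho-\beta|\le|\rho|$, we have $|\nu+2\rho_c|\le|\lambda+\rho|$, with equality only if $\beta=0$.

Let $\sigma_1$ be any discrete series with the same infinitesimal character, and use the subscript $1$ for its invariants. By \cite{schmid}, the highest weights $\nu$ of its $K$-types are $\Lambda_1$ plus a sum of roots positive on $\lambda_1$, and $\Lambda_1$ has multiplicity one. So $|\nu+2\rho_c|\geq|\lambda_1+\rho_1|=|\lambda+\rho|$, with equality only if $\nu=\Lambda_1$. A $K$-type common to $\sigma_1$ and $W\otimes\bigwedge^\bullet\p^-$ therefore has highest weight $\Lambda=\Lambda_1$, and then $\sigma_1=\sigma$. This proves the first two assertions. For the last one, $\sigma_1$ is a module $A_{\mathfrak q}(\lambda')$ by \cite[Theorem 1.8]{salamanca}, and $1$-regularity forces it to be a discrete series \cite{VZ}.
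\end{proof}

The wedge product pairs $C^i(\sigma)$ perfectly with $C^{rs-i}(\sigma^\vee)$. Consequently $W^*=W^\vee\otimes\bigwedge^{rs}(\p^-)^*$ occurs exactly once in $C^\bullet(\sigma^\vee)$, in degree $ms$. We fix a lowest weight vector $\Xi^*_\sigma$ of norm one in it; it pairs non-trivially with $\Xi_\sigma$. We also fix a unit vector $u_\sigma$ of weight $-\Lambda$ in the minimal $K$-type of $\sigma^\vee$. The same notation is used for tensor products over the real places.

\section{Shimura varieties, coherent cohomology and periods}

\subsection{Rational structures}\label{sect:rat}
A frame defines a Shimura datum for $G$, with base point
$$h(z)=\big(\diag(1_{r_v},(\bar z/z)1_{s_v})\big)_v.$$
It differs from the datum of \cite{GHL} by a central cocharacter. Put
$$\HH^\bullet(G)=H^\bullet(\p^-,C^\infty([G])),$$
where all functions are $K$-finite and $K$, $\p^-$ now refer to $G_\infty$. This is a graded algebra with an action of $K\times G(\A_f)$. By \cite{H90}, the space $(\HH^\bullet(G)\otimes W)^K$ is the coherent cohomology of the automorphic vector bundle $[W]$ attached to a $K$-module $W$, and
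\begin{equation}\label{spectral}
\HH^\bullet(G)=\bigoplus_\pi m(\pi)\,H^\bullet(\p^-,\pi_\infty)\otimes\pi_f .
\end{equation}

The frame defines $K_\C$ and its representations over $\Qbar$. So the canonical models of the bundles $[W]$, see \cite{H85} and \cite[Chapter III]{milne}, give a $\Qbar$-structure on $\HH^\bullet(G)=\bigoplus_WH^\bullet([W])\otimes W^\vee$. Its elements will be called \emph{rational}. The same definition applies to tori. If $h$ is trivial, then $G$ is totally definite, and a function is rational if its values on $G(\A_f)$ are algebraic. We shall use only the following standard properties.

\begin{enumerate}
\item[(R1)] Rationality is preserved by $G(\A_f)$, by $K_\C(\Qbar)$ and by cup products.
\item[(R2)] It is preserved by pull-back along morphisms of Shimura data which respect the base points. It is also preserved by the change of base point given by right translation by an element of $G_\infty$ with algebraic entries.
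\item[(R3)] (Serre duality.) Let $D=\dim\p^-$. Integration over $[G]$ maps the rational elements of $\HH^D(G)$ onto $c\,\Qbar$, where $c\ne0$ depends only on the signatures. The induced pairing of $\HH^i(G)$ with $\HH^{D-i}(G)$ is perfect at each level and $K$-type.
\item[(R4)] Let $(T,h)$ be a torus datum with $T_\infty$ compact, and let $l$ be a character of $T_\infty$. There is $p(l)\in\C^\times$ such that a function of weight $l$ on $[T]$ is rational if and only if its values on $T(\A_f)$ lie in $p(l)\Qbar$.
\end{enumerate}

\begin{lem}\label{lem:CMtest}
Let $T\subset G$ be a maximal torus through which $h$ factors. Let $\Phi\in\HH^0(G)$ have weight $l$ under $T_\infty$. If $\Phi(G(\A_f))\subset p(l)\Qbar$, then $\Phi$ is rational.
\end{lem}

\begin{proof}
By (R1), (R2) and (R4), the linear forms $\Phi\mapsto p(l)^{-1}\Phi(y)$, for $y\in G(\A_f)$, are defined over $\Qbar$ on the space of weight $l$. They have no common kernel, since $G(F^+)$ is dense in $G_\infty$.
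\end{proof}

\subsection{Automorphic $Q$-periods}\label{sect:Q}
Let $\sigma=\bigotimes_v\sigma_v$ be of interval type at every real place. Let $j:\sigma^\vee\to C^\infty([G])$ be a homomorphism of Harish-Chandra modules. We call $f=j(u_\sigma)$ a \emph{form of type} $\sigma^\vee$. It determines $j$, and hence the cocycle $j(\Xi_\sigma^*)$, whose class we denote by $[f]\in\HH^\bullet(G)$. This cocycle is harmonic and has the same norm as $f$. We say that $f$ is \emph{rational} if $[f]$ is.

Suppose that $\sigma$ is $1$-regular at the non-compact places. A representation which contributes the $K$-type $W^*$ to \eqref{spectral} has the infinitesimal character of $\sigma^\vee$, by \cite{CO}. By Lemma \ref{lem:cochains} its archimedean component is then $\sigma^\vee$. So $f\mapsto[f]$ identifies the forms of type $\sigma^\vee$ with the lowest weight vectors of type $W^*$ in $\HH^\bullet(G)$. This space is a semisimple admissible $G(\A_f)$-module defined over $\Qbar$. Each of its isotypic components is therefore spanned by rational forms.

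\begin{defn}
Let $\pi$ be an automorphic representation of $G$ with $\pi_\infty=\sigma^\vee$. Its \emph{automorphic $Q$-period} is $Q(\pi)=\<f,f\>$, where $f\neq0$ is a rational form of type $\sigma^\vee$ in the $\pi$-isotypic space.
\end{defn}

Theorem \ref{main} will show that $Q(\pi)$ is independent of $f$ modulo $\Qbar^\times$, whatever the multiplicity of $\pi$ may be.

\section{Theta lifts for algebras with involution}

\subsection{The Weil representation}\label{sect:weil}
We fix a non-trivial character $\psi$ of $F^+\backslash\A$, a non-zero element $\vartheta\in F$ of trace zero, and a Hecke character $\mu$ of $F$ which extends $\eta$. Write $\mu_v(z)=(z/|z|)^{e_v}$ at a real place $v$; the integer $e_v$ is odd. For a hermitian space $E$ over $F$, these data define a Weil representation $\omega$ of $U(E)(\A)$ and theta functions $\theta_\varphi$ on $[U(E)]$, for $\varphi\in\omega$; see \cite{kudla94}. Both are multiplicative in orthogonal sums.

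A vector of $\omega_f$ is \emph{algebraic} if it is a $\Qbar$-valued function in a Schr\"odinger model. The algebraic vectors are stable under $U(E)(\A_f)$ and have algebraic inner products. Partial Fourier transforms preserve them.

Suppose that $E_v=\C^n\otimes\C^N$, with the form $J_{r,s}\otimes J_{p,q}$. Let $\epsilon_i$ ($1\le i\le p$) and $\epsilon_j'$ ($1\le j\le q$) be the standard weights of $U(p)\times U(q)$. We choose the signs of $\vartheta$ so that the Fock model of $\omega_v$ has the following form, cf.\ \cite{howe,li90}. It is the polynomial ring in variables
$$X_{ai},\qquad Y_{bi},\qquad X'_{aj},\qquad Y'_{bj}$$
of respective weights $e_a+\epsilon_i$, $-f_b-\epsilon_i$, $-e_a-\epsilon'_j$ and $f_b+\epsilon'_j$. The constant $1$ transforms under $U(r)$, $U(s)$, $U(p)$, $U(q)$ by the powers of the determinant with exponents
\begin{equation}\label{vacuum}
\tfrac{p-q+Ne_v}2,\qquad \tfrac{q-p+Ne_v}2,\qquad\tfrac{r-s+ne_v}2,\qquad\tfrac{s-r+ne_v}2 .
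\end{equation}
With suitably scaled variables, the coboundary of the complex $C^\bullet(\omega_v)$ for $U(r,s)$ is
\begin{equation}\label{dbar}
\sum_{a,b}\zeta_{ab}\wedge\Big(\sum_i\frac{\partial^2}{\partial X_{ai}\partial Y_{bi}}+\sum_jX'_{aj}Y'_{bj}\Big).
\end{equation}

\subsection{The inner product formula}
Let $B\subset\End_F(E)$ be a central simple subalgebra of degree $n\geq1$ which is stable under the adjoint. Let $A$ be its commutant, of degree $N$, and put $k=N-n$. The unitary groups $G$ and $G_A$ of $B$ and $A$ commute inside $U(E)$. Let $\xi$ be a character of $[U(1)]$, which we pull back to $G$ by the reduced norm, and put $\chi=\mu^N\tilde\xi$. The theta lift of an automorphic form $f$ on $G$ is
$$\theta_\varphi(f)(y)=\int_{[G]}\theta_\varphi(gy)\,\xi(g)f(g)\,dg,\qquad y\in G_A(\A).$$
The following is the inner product formula of Rallis. We go through its proof, as given in \cite{li92}, because $B$ is not split.

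\begin{prop}\label{prop:rallis}
Assume that $N>2n$ and that $G$ and $G_A$ are anisotropic. Let $f_1,f_2$ be eigenforms with the same parameter $\Pi$, and let $S$ be sufficiently large. Then there are an algebraic vector $\varphi_f$ and a number $a\in\Qbar^\times$ with the following properties. For every $\varphi=\varphi_\infty\otimes\varphi_f$, the lifts $\theta_\varphi(f_i)$ are eigenforms (or zero) with parameter
\begin{equation}\label{satake}
\Big((\Pi\otimes\chi)^\vee\boxplus|\cdot|^{\frac{k-1}2}\boxplus|\cdot|^{\frac{k-3}2}\boxplus\dots\boxplus|\cdot|^{\frac{1-k}2}\Big)\otimes\mu^n,
\end{equation}
and $\<\theta_\varphi(f_1),\theta_\varphi(f_2)\>$ equals
$$a\cdot\vol([G_A])\,\frac{L^S(\frac{k+1}2,\Pi\otimes\chi)}{\prod_{i=0}^{n-1}L^S(N-i,\eta^{N-i})}\int_{G_\infty}\xi(g)\<\omega(g)\varphi_\infty,\varphi_\infty\>\<gf_1,f_2\>\,dg.$$
\end{prop}

\begin{proof}
Weil's form of the Siegel formula \cite[Th\'eor\`eme 5]{weil} holds for arbitrary algebras with involution. For an involution of the second kind, his convergence condition is $N>2n$. The formula says that the mean of $\theta_\varphi(g_1y)\overline{\theta_\varphi(g_2y)}$ over $y\in[G_A]$ is an absolutely convergent Siegel Eisenstein series on the doubled group of $G$. The series is indexed by the maximal isotropic submodules of the doubled space. As $G$ is anisotropic, each of them is the graph of an element of $G(F^+)$. The mean is therefore $\sum_{\gamma\in G(F^+)}\<\omega(\gamma g_1)\varphi,\omega(g_2)\varphi\>$, and unfolding gives
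$$\<\theta_\varphi(f_1),\theta_\varphi(f_2)\>=\vol([G_A])\int_{G(\A)}\xi(g)\<\omega(g)\varphi,\varphi\>\<gf_1,f_2\>\,dg .$$

Outside $S$ we have an unramified dual pair with splitting characters $\mu^N$ and $\mu^n$, and we take the spherical vector. The local integral is then the stated Euler factor, by \cite[Theorem 3.1]{li92}. Formula \eqref{satake} is the unramified correspondence \cite{kudla86,minguez}.

Let $v\in S$ be finite. If $v$ splits as $u\bar u$ in $F$, put $B_0=B_u$. The isotropic space $E_u$ has dimension $nN\geq n^2$, so it contains a free $B_0$-module of rank one. If $v$ does not split, put $B_0=B\otimes_{F^+}F^+_v$. This algebra is split, and $E_v$ is a tensor product of hermitian spaces of dimensions $n$ and $N$. The second factor has Witt index at least $n$. So again $E_v$ contains an isotropic free $B_0$-module of rank one.

In both cases $G(F_v^+)$ is a closed subgroup of $B_0^\times$. The representation $\omega_v$ has a mixed model $C_c^\infty(B_0)\otimes\omega_0$, in which $G(F^+_v)$ acts on the first factor by translation, up to a character. Take $\varphi_v=1_\Omega\otimes\varphi_0$, where $\varphi_0\neq0$ is algebraic and $\Omega\subset B_0^\times$ is a small compact open subgroup. Then $\<\omega(g)\varphi_v,\varphi_v\>$ is a non-zero algebraic multiple of the characteristic function of $\Omega\cap G(F_v^+)$. We may assume that this group fixes $f_1$ and lies in the kernel of $\xi$. The places in $S$ thus contribute the factor $a$.
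\end{proof}

\subsection{A common hermitian space}\label{sect:common}
Let $L^+/F^+$ be a totally real extension of degree $N$ such that $L=FL^+$ splits $B$. Then $B\otimes_FL=\End_L(H)$ for a hermitian space $H$ of dimension $n$ over $L$, whose form is unique up to a scalar in $L^{+}$. We have $U(H)=G\times_{F^+}L^+$. Through the frame of $G$, the form of $H$ at a real place $w$ above $v$ becomes $\varepsilon_wJ_{r_v,s_v}$, with $\varepsilon_w=\pm1$. By scaling the form we can prescribe the signs $\varepsilon_w$ at will.

Let $E$ be $H$ regarded as an $F$-vector space, with the trace of the form. The commutant $A$ of $B$ in $\End_F(E)$ has degree $N$ and contains $L$. Suppose that $\varepsilon_w=1$ for $p_v$ of the places above $v$, and $\varepsilon_w=-1$ for the other $q_v$. Then
$$E_v=\bigoplus_{w|v}H_w=\C^n\otimes\C^N,\qquad\text{with the form }J_{r_v,s_v}\otimes J_{p_v,q_v}.$$
This gives a frame of $G_A$. The columns $i$ and $j$ of the variables in \S\ref{sect:weil} correspond to the places $w$ above $v$. The torus $T=\ker(N_{L/L^+})$ is the diagonal torus of $G_A$, and the base point of $G_A$ factors through it. We also frame $U(H)$ by means of the frame of $G$. Then $G\to R_{L^+/F^+}U(H)$ is a morphism of Shimura data which respects the base points.

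\begin{lem}\label{lem:common}
Let $B$ and $B'$ be framed algebras of degree $n$ with the same signatures. Let $N$ be a multiple of the indices of $B$ and $B'$, and assume that $N$ is even if $n$ is even. Then there is an extension $L^+$ of degree $N$ as above for which $L$ splits both algebras and for which, for any prescribed signs $\varepsilon_w$, the spaces $H$ and $H'$ can be taken isometric.
\end{lem}

\begin{proof}
Let $S_0$ be the finite set of finite places at which $G$ or $G'$ is not quasi-split. By weak approximation and Krasner's lemma there is a totally real $L^+$ of degree $N$ with a single place above each $v\in S_0$. Then $L$ splits $B$ and $B'$. Scale $H$ and $H'$ to have the prescribed signs. The quotient $d$ of their discriminants is totally positive. By Landherr's theorem it suffices to make $d$ a local norm at every finite place.

If $n$ is odd, scale $H'$ by $d$. Let $n$ be even. Let $w$ be a finite place of $L^+$ which does not split in $L$, and let $v$ be the place below it. Then $H_w$ and $H'_w$ are similar to spaces obtained from $F_v$ by extension of scalars. Since $n$ is even, $d$ is congruent modulo norms at $w$ to the quotient $d_v\in F_v^{+\times}$ of the discriminants of these two spaces. If $v\notin S_0$, then $d_v$ is a norm. If $v\in S_0$, the norm residue symbol of $d_v$ at $w$ is $\eta_v(d_v)^N=1$.
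\end{proof}

\section{Rationality of the theta lift}

\subsection{Theta classes of rank one}\label{sect:rankone}
We keep $L$, $H$ and the signs $\varepsilon_w$. We assume that $\varepsilon_w=1$ at the places where $H$ is definite. Two splittings of the metaplectic cover of $U(H)$ which are compatible with rational points differ by an automorphic character. So the restriction of $\omega$ to $U(H)$ is the Weil representation of $U(H)$ over $L$, formed with $\psi\circ\tr$, with $\vartheta$ and with some Hecke character $\mu_L$.

Let $w$ be a real place, with signature $(r,s)$. We attach to it an irreducible $U(r)\times U(s)$-module $Z_w$ of cocycles in $C^\bullet(\omega_w)$. If $\varepsilon_w=1$, we let $Z_w$ consist of the homogeneous polynomials of some fixed degree, either in the $X_a$ alone or in the $Y_b$ alone. If $\varepsilon_w=-1$, we let $Z_w$ consist of the elements
$$R(X')\,c_w,\qquad c_w=\bigwedge_{b=1}^s\Big(\sum_aX'_a\zeta_{ab}\Big),$$
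where $R$ is homogeneous of some fixed degree. These are cocycles by \eqref{dbar}. Put $Z=\bigotimes_wZ_w$, with the $\Qbar$-structure given by polynomials with algebraic coefficients. For $\Xi\in Z$ and $\varphi\in\omega_f$, the theta function of $\Xi\otimes\varphi$ defines a class
$$\theta(\Xi,\varphi)\in\HH^d(U(H)),\qquad d=\sum_{\varepsilon_w=-1}s_w .$$

\begin{prop}\label{prop:rankone}
There is $\kappa\in\C^\times$ such that $\kappa^{-1}\theta(\Xi,\varphi)$ is rational for all algebraic $\Xi\in Z$ and all algebraic $\varphi\in\omega_f$.
\end{prop}

\begin{proof}
Let $H_1$ be a hermitian space of dimension $3$ over $L$ which is definite of sign $\varepsilon_w$ at each real place $w$. Put $\tilde H=H_1\oplus H$, of dimension $\tilde n=n+3$. We frame it with signatures $(r+3,s)$, so that $U(H)\to U(\tilde H)$ respects the base points. Define $\tilde Z$ as we defined $Z$, with the same degrees, and let $\tilde\omega$ be the Weil representation of $U(\tilde H)$ formed with $\mu_L$. All three unitary groups have centre $T$. For a character $\nu$ of $[T]$ we write $\theta_\nu$ for the component of a theta function with central character $\nu$. Fix a character $\nu_0$ of $[T]$ by which $T_\infty$ acts on $\tilde Z$.

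\smallskip\noindent{\it Step 1: a multiplicity one statement.}
By Howe duality for $U(\tilde H)\times U(1)$, see \cite{MVW,minguez}, the representation $\tilde\omega_f$ has a unique irreducible quotient $\varrho_f$ with central character $\nu_{0,f}$, and the quotient map is unique up to a scalar. We claim that $\tilde Z\otimes\varrho_f$ occurs at most once in $\HH^d(U(\tilde H))$.

Let $\varrho$ be an irreducible space of automorphic forms with finite part $\varrho_f$. It is cuspidal, since $\tilde H$ is anisotropic. By the unramified correspondence,
$$L^S(s,\varrho\otimes\mu_L^{-1})=L^S(s,\nu')\prod_{i=0}^{\tilde n-2}\zeta_L^S\big(s+\tfrac{\tilde n-2}2-i\big)$$
for a unitary Hecke character $\nu'$. This function has a pole at $s_0=\tilde n/2$. By \cite[Theorem B.4]{liu}, such a pole implies that $\varrho$ has a non-zero theta lift to a space of dimension $\tilde n+1-2s_0=1$. In other words, $\varrho$ is not orthogonal to the theta functions of $U(\tilde H)$ formed with $\mu_L$ and with $\alpha\vartheta$ in place of $\vartheta$, for some $\alpha\in L^{+\times}$. Let $\varrho_\alpha$ be the space of these theta functions with central character $\nu_0$. By Howe duality it is irreducible or zero, and it depends only on $\alpha$ modulo norms. As $\varrho$ was arbitrary, the $\varrho_f$-isotypic space is a sum of spaces $\varrho_\alpha$.

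If $\varrho_\alpha$ has finite part $\varrho_f$, then $\alpha$ is a norm at every finite place. Otherwise some local component would occur in dimension one in both Witt towers, whereas its two first occurrence indices add up to $2\tilde n+2$, by \cite{SZ}. So the class of $\alpha$ is determined by its signs.

At a real place, $\varrho_\alpha$ is contained in one of the modules $P_+=\C[X,Y]$ and $P_-=\C[X',Y']$, according to the sign of $\alpha\varepsilon_w$. Write $(r,s)$ for the signature of $\tilde H$, and remove the common twist coming from $\mu_L$. The centres of $U(r)$ and $U(s)$ then act on $C^i(P_\pm)$ with the weights
$$\begin{array}{lll}
P_+:&\ i+\deg_X+\frac r2,&\ -i-\deg_Y-\frac s2;\\[2pt]
P_-:&\ i-\deg_{X'}-\frac r2,&\ -i+\deg_{Y'}+\frac s2 .
\end{array}$$

Let $\varepsilon_w=-1$. On $\tilde Z_w$ the first weight is negative and the second is $-s/2$. Hence $\tilde Z_w$ does not occur in $C^\bullet(P_+)$. It occurs in $C^i(P_-)$ only if $i=s+\deg_{Y'}\geq s$. For $i=s$ it occurs once. Indeed, the part of $\bigwedge^s(\p^-)^*$ on which $U(s)$ acts by $\det^{-1}$ is $\Sym^s\C^r$, and by Pieri's rule $\Sym^l(\C^r)^\vee$ occurs once in $\Sym^s\C^r\otimes\Sym^{l+s}(\C^r)^\vee$.

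Let $\varepsilon_w=1$. Then $\tilde Z_w$ occurs once in $C^0(P_+)$. It does not occur in $H^0(\p^-,P_-)$: this space is zero if $s>0$, and its first weight is negative if $s=0$.

It follows that $\varrho_\alpha$ can contribute $\tilde Z$ in degree $d$ only if $\alpha$ is totally positive, hence a norm, and that it then does so at most once. This proves the claim.

\smallskip\noindent{\it Step 2: rationality for one central character.}
Consider the space of equivariant maps from $\tilde Z\otimes\tilde\omega_f$ to the part of $\HH^d(U(\tilde H))$ with central character $\nu_0$. By Step 1 it has dimension at most one. Source and target are defined over $\Qbar$, so this space is stable under ${\rm Aut}(\C/\Qbar)$ and is spanned by a map defined over $\Qbar$. Thus there is $\kappa_0\neq0$ such that $\kappa_0^{-1}\theta_{\nu_0}(\tilde\Xi,\tilde\varphi)$ is rational for all algebraic $\tilde\Xi$ and $\tilde\varphi$.

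\smallskip\noindent{\it Step 3: the space $H_1$.}
Let $\theta^1(\varphi_1)$ be the value at the identity of the theta function of $U(H_1)$ attached to the constant $1$ of the Fock model and to a finite vector $\varphi_1$. Up to a fixed factor, it is the value of the Siegel theta series with coefficients $\varphi_1(x)$ at one CM point. Quotients of such series with algebraic coefficients are modular functions defined over $\Qbar$, and take algebraic values at CM points \cite{shimura98}. So there is $\kappa_1\neq0$ such that $\theta^1(\varphi_1)\in\kappa_1\Qbar$ for all algebraic $\varphi_1$. The same holds for the components $\theta^1_{\nu_1}(\varphi_1)$, which are finite algebraic combinations of such values.

Let $\nu_1$ be any character of $[T]$ by which $T_\infty$ acts on the constant $1$. Apply Proposition \ref{prop:rallis} over $L$ to the pair $(T,U(H_1))$, with $n=1$ and $N=3$. It shows that the $\nu_1$-component of some theta function attached to the constant $1$ is non-zero. After translation by an element of $U(H_1)(\A_f)$, we find an algebraic $\varphi_1$ with $\theta^1_{\nu_1}(\varphi_1)\in\kappa_1\Qbar^\times$.

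\smallskip\noindent{\it Step 4: restriction to $U(H)$.}
Given $\Xi\in Z$, let $\tilde\Xi\in\tilde Z$ be defined by the same polynomials. Its pull-back to $U(H)$ is $1\otimes\Xi$. The pull-back of $\theta_{\nu_0}(\tilde\Xi,\varphi_1\otimes\varphi)$ is therefore the finite sum
$$\sum_\nu\theta^1_{\nu_0/\nu}(\varphi_1)\,\theta_\nu(\Xi,\varphi).$$
By Step 2 and (R2), this sum is $\kappa_0$ times a rational class. By (R1), so is each of its terms. By Step 3, each $\theta_\nu(\Xi,\varphi)$ is then $\kappa_0/\kappa_1$ times a rational class. We may take $\kappa=\kappa_0/\kappa_1$.
\end{proof}

\subsection{The archimedean correspondence}\label{sect:arch}
We fix a real place $v$ and drop it from the notation. Let $\sigma$ be of interval type, with invariants $\lambda$, $m$, $q$ as in \S\ref{sect:ds}. Let $N>2n$, and put $p=N-q$ and $k=N-n$. If $\xi_v=\det^l$, put $t=l+Ne_v/2$ and $t'=ne_v/2$. By varying $\xi$ we can give $t$ any value in $\frac N2+\Z$. We assume the following.

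\begin{hyp}\label{hyp:arch}
If $m>0$, then $\lambda_m\geq t+\frac{k+1}2$. If $s>0$, then $\lambda_{m+1}\le t-\frac{k+1}2$. If $q>0$, then $\sigma$ is $(N-1)$-regular.
\end{hyp}

Define integers
\begin{align*}
x_a&=\lambda_a-t-\tfrac{k+1}2-(m-a)&&(1\le a\le m),\\
y_b&=t-\lambda_{m+b}-b-\tfrac{k-1}2&&(1\le b\le s),\\
x'_j&=t-\lambda_{m+s+j}-j+s+\tfrac{k+1}2&&(1\le j\le q).
\end{align*}
They satisfy $x_1\geq\dots\geq x_m\geq0$, as well as $0\le y_1\le\dots\le y_s$ and $s\le x_1'\le\dots\le x'_q$. Note that $p=m+k+s$. Let $P$ be the product of upper left minors of $(X_{ai})$ and of lower right minors of $(Y_{bi})$ and $(X'_{aj})$ which has the following degrees: $x_a$ in column $a$ of $X$, $y_b$ in column $m+k+b$ of $Y$, and $x'_j$ in column $j$ of $X'$.

The polynomial $P$ is a highest weight vector for $K$ and for $K_A=U(p)\times U(q)$. By \eqref{blattner} and \eqref{vacuum}, its $K$-weight in $\omega\otimes\xi$ is $\Lambda$. Its $K_A$-weight is
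$$\big((x_1,\dots,x_m,0^k,-y_1,\dots,-y_s)+t'+\tfrac{r-s}2\ ;\ (-x'_1,\dots,-x'_q)+t'+\tfrac{s-r}2\big).$$
By \eqref{blattner} again, this is the highest weight of the minimal $K_A$-type of the holomorphic discrete series $\tau$ of $U(p,q)$ with Harish-Chandra parameter
\begin{equation}\label{tau}
\big(\lambda_1,\dots,\lambda_m,\,t+\tfrac{k-1}2,\dots,t-\tfrac{k-1}2,\,\lambda_{m+1},\dots,\lambda_{m+s}\,;\,\lambda_{m+s+1},\dots,\lambda_n\big)+t'-t .
\end{equation}

Since $x'_1\geq s$, we can write $P=P_0\cdot\det(X'_{aj})_{a>m}^s$. Put
$$\Xi=P_0\cdot c_1\wedge\dots\wedge c_q,\qquad c_j=\bigwedge_{b=1}^s\Big(\sum_aX'_{aj}\zeta_{ab}\Big).$$
The $\zeta_0$-coefficient of $\Xi$ is $\pm P$. Each $c_j$ is an eigenvector of $K$, so $\Xi$ is a highest weight vector of type $W$ in $C^{qs}(\omega\otimes\xi)$. Moreover $P_0$ is homogeneous in each column, and no column involves both $X$ and $Y$. Hence $\Xi$ is the pull-back, along the diagonal, of an algebraic element of a space $\bigotimes_{w|v}Z_w$ as in \S\ref{sect:rankone}.

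The next statement is close to results of \cite{li90}. We include a proof, since we need it for the particular vector $P$.

\begin{prop}\label{prop:arch}
The representations $\sigma$ and $\tau$ correspond to each other in $\omega\otimes\xi$, and
$$I_\infty=\int_{U(r,s)}\xi(g)\<\omega(g)P,P\>\<\sigma^\vee(g)u_\sigma,u_\sigma\>\,dg>0 .$$
\end{prop}

\begin{proof}
It suffices to show that the Hilbert space of $\omega\otimes\xi$ contains $\sigma\otimes\tau$ as a closed subspace on which $P$ has a non-zero projection. Indeed, this projection is then a highest weight vector of the minimal $K$-type of $\sigma$, and Schur orthogonality gives $I_\infty>0$.

If $q=0$, then $P$ is annihilated by $\p^-$, by \eqref{dbar}. It therefore generates the unitary lowest weight module $\sigma$ under $U(r,s)$, and it generates $\tau$ under the compact group $U(p)$.

Let $q>0$. Under $U(p,q)$ we have $\omega=\C[X,X']\otimes\C[Y,Y']$, and accordingly $P=P_1\otimes P_2$. On the first factor, the space $\p^-$ of $U(p,q)$ acts by the operators $\sum_a\partial^2/\partial X_{ai}\partial X'_{aj}$. They annihilate $P_1$, which involves only the first $m$ rows of $X$ and the last $q$ rows of $X'$. On the second factor, $\p^+$ acts by the operators $\sum_b\partial^2/\partial Y_{bi}\partial Y'_{bj}$. They annihilate $P_2$.

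Let $y\in U(p,q)$ be a positive hermitian matrix. Let $U_0$ be a finite-dimensional $K_A$-stable subspace of a unitary module, and suppose that it is annihilated by $\p^-$ or by $\p^+$. The compression of $y$ to $U_0$ is then the action of the middle factor of a Harish-Chandra decomposition of $y$. This factor is positive hermitian, so the compression is positive definite. This applies to the $K_A$-spans of $P_1$ and $P_2$, hence to their tensor product, and hence to the irreducible $K_A$-module $U$ generated by $P$. It also applies to the minimal $K_A$-type of $\tau$, which we identify with $U$.

Denote the two compressions to $U$ by $\omega_U(y)$ and $\tau_U(y)$. The function $\tr(\omega_U(y)\tau_U(y)^*)$ is left $K_A$-invariant, so it is positive on all of $U(p,q)$. The representation $\tau$ is integrable by \cite{HS}, because $\lambda_{m+s}-\lambda_{m+s+1}>N-1$. The integral of this function is therefore finite and non-zero. It follows that $U$, and with it $P$, has a non-zero projection on the $\tau$-isotypic subspace.

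By \cite[Theorem 6.1]{howe}, that subspace is $\sigma_1\otimes\tau$ for an irreducible unitary representation $\sigma_1$. By \cite{przebinda}, the infinitesimal character of $\sigma_1$ is obtained from \eqref{tau} by deleting the string of length $k$ and undoing the shift; so it is that of $\sigma$. The projection of $\Xi$ is non-zero, since its $\zeta_0$-coefficient is. Thus $W$ occurs in $C^\bullet(\sigma_1)$, and Lemma \ref{lem:cochains} gives $\sigma_1=\sigma$.
\end{proof}

\subsection{The lift of a rational form}
Let $\sigma$ be of interval type at every real place, and let $N>2n$ and $\xi$ satisfy Hypothesis \ref{hyp:arch} everywhere. Take $L$, $H$, $E$ and $A$ as in \S\ref{sect:common}, where $q_v$ is the invariant $q$ of $\sigma_v$. As $q_v=0$ whenever $s_v=0$, the group $G_A$ satisfies Hypothesis \ref{hyp}.

We call a non-zero number \emph{universal} if its absolute value modulo $\Qbar^\times$ depends only on $F$, on the signatures, and on
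$$\sigma,\quad\psi,\quad\vartheta,\quad\mu,\quad\xi,\quad L,\quad(\varepsilon_w),\quad H .$$
In particular, it does not depend on the subalgebra $B\subset\End_L(H)$.

\begin{thm}\label{thm:lift}
Let $f_1,f_2$ be rational eigenforms of type $\sigma^\vee$ on $G$ with the same parameter $\Pi$. Then there are rational elements $\Phi_1,\Phi_2\in\HH^0(G_A)$, which are highest weight vectors for the minimal $K_A$-type of $\tau$ and eigenforms with parameter \eqref{satake}, such that
$$\<\Phi_1,\Phi_2\>\in\Qbar^\times\cdot C_0\cdot L^S(\tfrac{k+1}2,\Pi\otimes\chi)\,\<f_1,f_2\>$$
for a universal constant $C_0>0$.
\end{thm}

\begin{proof}
Let $P$ and $\Xi$ now denote the tensor products over all real places. Let $f=j(u_\sigma)$ be one of the $f_i$, let $\varphi$ be the algebraic vector of Proposition \ref{prop:rallis}, and put $\Phi=\theta_{P\otimes\varphi}(f)$. The quotient $[G_A]$ is compact, so $\Phi$ generates a unitary module. By Howe duality \cite{howe} and Proposition \ref{prop:arch}, this module is $\tau$-isotypic at infinity. Since $P$ is a highest weight vector of the minimal $K_A$-type of $\tau$, the form $\Phi$ is annihilated by $\p^-$. Thus $\Phi\in\HH^0(G_A)$.

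Let $y\in G_A(\A_f)$. The bilinear form
$$(R,u)\mapsto\int_{[G]}\theta_{R\otimes\omega(y)\varphi}(g)\,\xi(g)\,j(u)(g)\,dg$$
defines a homomorphism $\ell:\omega_\infty\otimes\xi_\infty\to\sigma$, and $\Phi(y)$ is the value of $\ell(P)$ on $u_\sigma$. By Lemma \ref{lem:cochains} we have $\ell(\Xi)=z\,\Xi_\sigma$ for a scalar $z$. Taking $\zeta_0$-coefficients shows that $\Phi(y)$ is $z$ times a non-zero constant. Pairing with $\Xi_\sigma^*$ shows the same for
\begin{equation}\label{cup}
\int_{[G]}\theta(\Xi,\omega(y)\varphi)\cup\xi\cup[f].
\end{equation}
Both constants depend only on the archimedean choices.

Consider the three factors in \eqref{cup}. The first is the pull-back of a theta class on $U(H)$. By Proposition \ref{prop:rankone} and (R2), it is $\kappa$ times a rational class. The number $\kappa$ is universal. Indeed, it is attached to the framed space $H$, and two frames of $H$ with the same signs differ by an element of $U(H)_\infty$ with algebraic entries, so that (R2) applies. The second factor is pulled back from the torus $U(1)$. By (R4) and (R2), it is a universal multiple of a rational class. The third factor is rational. By (R3), there is thus a universal $\kappa'$ such that $\Phi(y)\in\kappa'\Qbar$ for all $y\in G_A(\A_f)$.

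The form $\Phi$ has a weight $l$ under $T_\infty$. The datum $(T,h)$ and the weight $l$ depend only on the list above, so $p(l)$ is universal. By Lemma \ref{lem:CMtest}, the form $p(l)\kappa'^{-1}\Phi$ is rational. We let $\Phi_1$ and $\Phi_2$ be the two forms so obtained.

Their inner product is given by Proposition \ref{prop:rallis}, in which the archimedean integral equals $\<f_1,f_2\>\prod_vI_{\infty,v}$. The numbers $I_{\infty,v}$ are non-zero by Proposition \ref{prop:arch}. They are universal, and so are $\vol([G_A])$ and the values $L^S(N-i,\eta^{N-i})$.
\end{proof}

\section{Proof of the period relations}

\subsection{Statement of the main theorem}
Fix $n\geq2$ and signatures $(r_v,s_v)$ which satisfy Hypothesis \ref{hyp}. Let $\sigma$ be a discrete series of $\prod_vU(r_v,s_v)$ which is of interval type at every place, and $4n$-regular at every place with $s_v>0$.

\begin{thm}\label{main}
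There are conjugate self-dual Hecke characters $\chi_1,\chi_2$ of $F$ and a constant $C\in\C^\times$ with the following property. Let $G$ be the unitary group of any algebra of degree $n$ over $F$ with these signatures, and let $\pi$ be an automorphic representation of $G$ with $\pi_\infty=\sigma^\vee$ and parameter $\Pi$. Then $Q(\pi)$ is well defined modulo $\Qbar^\times$, and
\begin{equation}\label{formula}
Q(\pi)\sim C\cdot\frac{L^S(2n+\frac12,\Pi\otimes\chi_2)}{L^S(n+\frac12,\Pi\otimes\chi_1)} .
\end{equation}
In particular, if $(G',\pi')$ is a second such pair, and if $\pi$ and $\pi'$ have the same parameter at almost all places, then $Q(\pi)\sim Q(\pi')$.
\end{thm}

The Hecke eigenvalues of a rational form are algebraic. So the choice of the finite set $S$ is immaterial here, and we shall enlarge it freely.

\subsection{Proof of Theorem \ref{main}}

\subsubsection*{Step 1: choice of the characters}
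Put $N_1=3n$ and $k_1=2n$. By regularity we can choose a character $\xi_1$ such that $(\sigma,N_1,\xi_1)$ satisfies Hypothesis \ref{hyp:arch} at every place. At a definite place this only asks that $t$ be small enough. Let $\tau$ be the resulting holomorphic discrete series \eqref{tau} of $\prod_vU(p_v,q_v)$, and put $\chi_1=\mu^{N_1}\tilde\xi_1$.

The representation $\tau$ is itself of interval type, for a group of degree $3n$, and its invariant $q$ is zero at every place. At a place where $U(p_v,q_v)$ is not compact, the two blocks of \eqref{tau} are separated by $\lambda_{m+s}-\lambda_{m+s+1}\geq4n+1$. Put $N_2=7n$ and $k_2=4n$. We can then choose $\xi_2$ such that $(\tau,N_2,\xi_2)$ satisfies Hypothesis \ref{hyp:arch} at every place. Put $\chi_2=\chi_1\mu^{N_2-n}\tilde\xi_2$. None of these choices involves $G$ or $\pi$.

\subsubsection*{Step 2: choice of the groups}
Let $(G,\pi)$ and $(G',\pi')$ be any two pairs as in the theorem, with algebras $B$ and $B'$. Their parameters need not agree. By Lemma \ref{lem:common} we find an extension $L_1$ of degree $N_1$, signs and a hermitian space which serve for both. Let $A$ and $A'$ be the two commutants. They have degree $3n$ and the same signatures, and their indices divide $n$. By Lemma \ref{lem:common} again, we find an extension $L_2$ of degree $N_2$ and a hermitian space which serve for both $A$ and $A'$, with all signs equal to $1$. The groups of the commutants at this second stage are totally definite.

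All universal constants of the two stages are now the same for $G$ and for $G'$. We carry out the next two steps for $G$, and denote such constants by $C_1,C_2,\dots$.

\subsubsection*{Step 3: norms of holomorphic forms on $G_A$}
Fix a level. Let $\mathcal M\subset\HH^0(G_A)$ be the space of forms of this level which are highest weight vectors for the minimal $K_A$-type of $\tau$, and which have the parameter \eqref{satake} formed with $\Pi$, $\chi_1$ and $k_1$. It is finite-dimensional and has a rational basis $\Phi_1,\dots,\Phi_d$.

The complex conjugates of the elements of $\mathcal M$ are forms of type $\tau^\vee$. Their classes lie in the top degree, and they pair perfectly with $\mathcal M$. By (R3) they therefore fill out the rational subspace which is cut out by the dual $K_A$-type, weight and Hecke eigenvalues. Hence there are rational forms $g_1,\dots,g_d\in\overline{\mathcal M}$ of type $\tau^\vee$ such that
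$$\int_{[G_A]}\Phi_ig_j=C_1\delta_{ij}.$$
The Gram matrix of the $g_j$ is thus $|C_1|^2$ times the inverse of the Gram matrix of the $\Phi_i$, up to transposition.

Apply Theorem \ref{thm:lift} to $G_A$, to $(\tau,N_2,\xi_2)$ and to the forms $g_i,g_j$. Their parameter is the dual of \eqref{satake}. So the $L$-value which occurs is
$$L^S(2n+\tfrac12,\Pi\otimes\chi_2)\cdot\prod_{i=n+1}^{3n}L^S(i,\chi_2\chi_1^{-1}),$$
in which the product is non-zero and independent of $\Pi$. The lifts are rational forms on a totally definite group. On such a group rationality is preserved by complex conjugation, so by (R3) their inner product lies in $C_2\Qbar$. We obtain
$$\<g_i,g_j\>\in C_3\,L^S(2n+\tfrac12,\Pi\otimes\chi_2)^{-1}\,\Qbar .$$
Inverting the Gram matrix gives
\begin{equation}\label{holo}
\<\Phi,\Phi'\>\in C_4\,L^S(2n+\tfrac12,\Pi\otimes\chi_2)\,\Qbar\qquad\text{for all rational }\Phi,\Phi'\in\mathcal M .
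\end{equation}

\subsubsection*{Step 4: conclusion}
Let $f\neq0$ be a rational form of type $\sigma^\vee$ in the $\pi$-isotypic space. Apply Theorem \ref{thm:lift} to $G$, to $(\sigma,N_1,\xi_1)$ and to $f_1=f_2=f$. For a suitable level we get a rational $\Phi\in\mathcal M$ with
$$\<\Phi,\Phi\>\sim C_5\,L^S(n+\tfrac12,\Pi\otimes\chi_1)\,\<f,f\>\neq0 .$$
Comparison with \eqref{holo} yields
$$\<f,f\>\cdot\frac{L^S(n+\frac12,\Pi\otimes\chi_1)}{L^S(2n+\frac12,\Pi\otimes\chi_2)}\sim\frac{C_4}{C_5}.$$
So $Q(\pi)$ does not depend on $f$. By Step 2, the same relation holds for $(G',\pi')$, with the same right-hand side. Since the two pairs were arbitrary, the class of the left-hand side modulo $\Qbar^\times$ is independent of the pair. We take $C$ in this class.\qed

\begin{rem}
Write $\chi_{i,v}(z)=(z/\bar z)^{t_i}$. By construction, at a non-compact place $t_1$ lies between $\lambda_m$ and $\lambda_{m+1}$, and $t_2$ lies between $\lambda_{m+s}$ and $\lambda_{m+s+1}$. Both values in \eqref{formula} are critical. For $s=1$, exactly one Hodge number changes sides as one passes from the denominator to the numerator. This is the shape which Deligne's conjecture predicts, cf.\ \cite{H97,HL}.
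\end{rem}

\subsection{Application to Deligne's periods}\label{sect:deligne}
Suppose that $G$ has signature $(n-1,1)$ at one place $v_0$ and $(n,0)$ at the others, with $F^+\neq\Q$. Let $V$ be an irreducible algebraic representation of $R_{F^+/\Q}G$ over $\Qbar$. Let $\pi_1,\dots,\pi_n$ be the discrete series which have cohomology with coefficients in $V$, and assume that they are $4n$-regular at $v_0$. Let $\pi_f$ be such that each $\pi_j\otimes\pi_f$ is automorphic with multiplicity one. Then
$$M(\pi_f)=\Hom_{G(\A_f)}\big(\pi_f,H^{n-1}(Sh(G),V)\big)$$
has dimension $n$. It carries a Betti structure and a de Rham structure over $\Qbar$, and it is the sum of $n$ Hodge lines, one for each $\pi_j$. The complex conjugate Shimura variety provides a second de Rham structure, namely the complex conjugate of the one attached to $(\overline{\pi}_f,\overline V)$.

Let $\omega_j$ and $\omega_j^c$ be vectors in the $j$-th line which give rational generators of the graded pieces of the two de Rham structures. Define the motivic period $Q_j$ by $\omega_j=Q_j\omega_j^c$, and let $\delta$ be the determinant of a Betti basis with respect to $\omega_1,\dots,\omega_n$; cf.\ \cite{H97,HL}. Let $M'$ be any pure motive of rank $n'$ such that $M(\pi_f)\otimes M'$ has no Hodge type $(p,p)$. The local Deligne period $c^\pm(M(\pi_f)\otimes M',\imath_{v_0})$ is, modulo $\Qbar^\times$, the determinant of a Betti basis with respect to a mixed basis. That basis consists of graded generators of the first de Rham structure in the types $p<q$, and of the second in the types $p>q$.

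\begin{cor}
Let $(G',\pi'_f)$ be a second pair of this kind, with the same $V$ and the same parameter at almost all places. Then the following numbers agree, modulo $\Qbar^\times$, for $M=M(\pi_f)$ and for $M=M(\pi'_f)$:
$$Q_1,\ \dots,\ Q_n,\qquad|\delta|,\qquad\delta^{-n'}c^\pm(M\otimes M',\imath_{v_0}),\qquad|c^\pm(M\otimes M',\imath_{v_0})| .$$
\end{cor}

\begin{proof}
Choose invariant hermitian forms over $\Qbar$ on $V$ and on $\pi_f$. The cup product then gives a non-degenerate sesquilinear form $(x,y)=\int x\wedge\bar y$ on $M(\pi_f)$. It takes algebraic values on Betti classes, and the Hodge lines are mutually orthogonal. Hence $|\delta|^{-2}\sim\prod_j(\omega_j,\omega_j)$. Poincar\'e duality in de Rham cohomology gives $(\omega_j,\omega_j^c)\sim(2\pi i)^{n-1}$, and so $Q_j\sim(2\pi i)^{1-n}(\omega_j,\omega_j)$.

The graded pieces of de Rham cohomology are identified with coherent cohomology over $\Qbar$ by equivariant differential operators, which depend only on $V$; see \cite{faltings} and \cite[\S2.2]{H97}. Thus $(\omega_j,\omega_j)\sim c_j\,Q(\pi_j\otimes\pi_f)$, where $c_j$ depends only on $V$ and $j$. Theorem \ref{main} now gives the assertion for the $Q_j$ and for $|\delta|$.

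Finally, replace the generators of the second de Rham structure in the mixed basis by those of the first. This turns $c^\pm$ into $\delta^{n'}\delta(M')^n$. It multiplies $c^\pm$ by periods of $M'$ and by a monomial in the $Q_j$, whose exponents depend only on the Hodge types. The last two assertions follow.
\end{proof}

\end{document}
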